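\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{\textbf{The local Calder\'on problem and unique continuation for anisotropic conductivities in $W^{1,p}$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize\noindent\textbf{Abstract.}
We study the local Calder\'on problem for conductivities $A(x,a(x))$ of class $W^{1,p}$, $p>n$, for which Alessandrini and Gaburro proved uniqueness at the boundary. We show that if $n\ge4$ uniqueness in the interior fails for every finite $p$. This happens on every Lipschitz domain, for every accessible portion which is not dense in the boundary, and arbitrarily close to the homogeneous conductivity. The cause is that, for $n\geq4$, unique continuation fails for $\dv(\sigma\nabla u)=0$ with $\sigma$ in all the spaces $W^{1,p}$, $p<\infty$, and even with $\nabla\sigma$ subexponentially integrable. In dimension three we prove the opposite: unique continuation holds for $\sigma\in W^{1,p}$ with $p$ finite and large enough.\par}

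\section{Introduction.}

Let a conductor occupy a bounded Lipschitz domain $\Omega\subset\R^n$, and let its conductivity be a symmetric, positive definite matrix $\sigma(x)$. A voltage $f$ applied to $\partial\Omega$ generates the potential $u\in H^1(\Omega)$ which has trace $f$ and solves
\begin{equation}\label{eq}
\dv(\sigma\nabla u)=0 .
\end{equation}
Suppose that only a nonempty open set $\Gamma\subset\partial\Omega$ is accessible, and let $H^{1/2}_{co}(\Gamma)$ consist of the $f\in H^{1/2}(\partial\Omega)$ supported in $\Gamma$. The measurements are then described by the local Dirichlet-to-Neumann (D-N) map, that is, by the symmetric operator $\Lambda^\Gamma_\sigma$ with
\[
\langle\Lambda_\sigma^\Gamma f,f\rangle=\int_\Omega\sigma\nabla u\cdot\nabla u,\qquad f\in H^{1/2}_{co}(\Gamma).
\]
The local version of Calder\'on's problem \cite{C} asks whether $\Lambda^\Gamma_\sigma$ determines $\sigma$.

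For isotropic $\sigma$ and $\Gamma=\partial\Omega$, the classical results \cite{KV,SU,A1} have been extended to conductivities in $W^{1,n}$, by Haberman \cite{H} for $n=3,4$ and by Chen, Jiang, Liu and Tao \cite{CJLT} in higher dimensions. An anisotropic $\sigma$ can be determined at most up to a change of variables fixing $\Gamma$. Lassas and Uhlmann \cite{LU} showed that there is no other ambiguity in the analytic category, and a recent preprint of OpenAI \cite{O1} does so in the $C^\infty$ category. In the negative direction, Daud\'e, Kamran and Nicoleau \cite{DKN} gave H\"older continuous counterexamples with data on one end of a cylinder $[0,1]\times\mathbb T^{n-1}$, and \cite{O2} gives bounded measurable ones with full data.

Alessandrini and Gaburro \cite{AG1,AG2} removed the freedom of changing variables by assuming $\sigma(x)=A(x,a(x))$, with $A$ known and increasing in its last argument and $a$ an unknown scalar function; see also \cite{A1,L,CG}. For $A$ and $a$ of class $W^{1,p}$, $p>n$, they proved that the local D-N map stably determines the conductivity on $\Gamma$. They also proved that if two such functions $a,b$ give the same map and $a-b$ is smooth, then $a-b$ vanishes to infinite order on $\Gamma$. They reached the interior only when $a-b$ is piecewise analytic and $p=\infty$.

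The restriction $p=\infty$ comes from unique continuation. This property holds for all bounded measurable conductivities if $n=2$, see \cite{A2}. For $n\ge3$ it holds if $\sigma$ is Lipschitz \cite{AKS} or, as Jeznach \cite{J} has shown, log-Lipschitz. It also holds for \emph{isotropic} $\sigma\in W^{1,p}$, $p>n$, by the work of Wolff \cite{W} and of Koch and Tataru \cite{KT}. The examples of Pli\'s \cite{P}, Miller \cite{Mi} and Mandache \cite{Ma} show that H\"older continuity is not enough. However, their coefficients have unbounded variation along the direction of decay, so they do not belong even to $W^{1,1}$. To our knowledge, the case of a general matrix $\sigma\in W^{1,p}$, $n<p<\infty$, had not been decided for any $p$ or any $n\ge3$.

We find that the answer depends on the dimension, and we draw the consequences for the inverse problem.

\noindent(i) If $n\ge4$, unique continuation fails for a conductivity which lies in $W^{1,p}$ for all $p<\infty$. The threshold is the exponential integrability of $\nabla\sigma$ (Theorem \ref{T4}, Remark \ref{sharp}).

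\noindent(ii) If $n=3$, unique continuation holds for all $\sigma\in W^{1,p}$, $p\ge30$ (Theorem \ref{T3}).

\noindent(iii) If $n\ge4$, the local D-N map does not determine the conductivity in the class of \cite{AG2}, for any finite $p$, not even up to a change of variables (Theorem \ref{TN}). As a complement, we deduce from \cite{O1} that it does when the data are smooth (Theorem \ref{TS}).

The dimension enters as follows. A solution of high frequency resembles $e^{-kt}\cos kx_1$, and it feels only the conductivity in the $(t,x_1)$-plane. Pli\'s and Miller increase the rate of decay by switching back and forth between two such planes, which takes three variables. We confine the switching to thin slabs, transversal to a fourth variable, which fill a very small fraction of the volume. Between the slabs the solution is an almost harmonic function of two variables. In $\R^3$ a thin slab has room for one plane only, and in a plane the oscillations of a metric can be removed by isothermal coordinates. This is what makes a Carleman weight available.

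Section \ref{S2} contains the statements. Section \ref{S3} constructs the solutions on which the counterexamples rest, and Section \ref{S4} constructs the Carleman weights. The main theorems are proved in Section \ref{S5}.

\section{Main results.}\label{S2}

All functions are real valued, and $Sym_n$ is the space of symmetric $n\times n$ matrices. We fix a nondecreasing function $\Theta:[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{Theta}
\int_1^\infty\frac{\Theta(s)}{s^2}\,ds<\infty ,
\end{equation}
for instance $\Theta(s)=s^\beta$ with $0<\beta<1$, or $\Theta(s)=s/\log^2(e^2+s)$.

\subsection{Unique continuation.}

We denote by $t$ the first coordinate of $\R^n$.

\begin{theorem}[Failure of unique continuation for $n\ge4$]\label{T4}
Let $n\ge4$. There exist a continuous $\sigma:\R^n\to Sym_n$, with $\frac12I\le\sigma\le2I$, and a solution $u\in C^\infty(\R^n)$ of \eqref{eq} such that

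\textnormal{(a)} $\sigma\in W^{1,p}_{loc}$ for every $p<\infty$, and $\exp\Theta(K|\nabla\sigma|)\in L^1_{loc}$ for every $K>0$;

\textnormal{(b)} $\sigma$ is smooth for $t<0$, and $\sigma=I$ for $t\ge0$;

\textnormal{(c)} $u=0$ for $t\ge0$, and the hyperplane $\{t=0\}$ is contained in $\supp u$.

\noindent Given $p<\infty$ and a ball $B$, the norm $\|\sigma-I\|_{W^{1,p}(B)}$ can be taken arbitrarily small.
\end{theorem}

\begin{remark}\label{sharp}
One cannot take $\Theta(s)=s$. If $\exp(c|\nabla\sigma|)\in L^1(B)$ for some $c>0$, then $\|\nabla\sigma\|_{L^p(B)}\le Cp$. Morrey's inequality with $p=\log(1/r)$ then shows that $\sigma$ has modulus of continuity $Cr\log(1/r)$, so unique continuation holds by \cite[Theorem 1.1]{J}.
\end{remark}

\begin{theorem}[Unique continuation for $n=3$]\label{T3}
Let $\Omega\subset\R^3$ be open and connected, and let $\sigma\in W^{1,p}_{loc}(\Omega,Sym_3)$, $p\ge30$, be positive definite at every point. If a solution $u\in H^1_{loc}(\Omega)$ of \eqref{eq} vanishes on a nonempty open set, then $u\equiv0$.
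\end{theorem}

Thus \emph{there is a finite $p$ such that unique continuation holds for all conductivities in $W^{1,p}$ if and only if $n\le3$.}

\subsection{The local Dirichlet-to-Neumann map.}

The following is the class $\mathcal H$ of \cite{AG1,AG2}, with the dependence on $p$ displayed.

\begin{definition}
Let $p>n$ and $\lambda>1$. We write $A\in\mathcal H_p$ if $A$ and $D_sA$ belong to $W^{1,p}(\Omega\times[\lambda^{-1},\lambda],Sym_n)$, if $A(\cdot,s)$ and $D_sA(\cdot,s)$ are bounded in $W^{1,p}(\Omega)$ uniformly in $s$, and if, for some $\mathcal F>0$,
\[
\lambda^{-1}I\le A(x,s)\le\lambda I,\qquad D_sA(x,s)\ge\mathcal F I .
\]
For $a\in W^{1,p}(\Omega)$ with values in $[\lambda^{-1},\lambda]$ we set $\sigma_a(x)=A(x,a(x))$. Then $\sigma_a\in W^{1,p}(\Omega)$.
\end{definition}

A change of variables $\Phi$ transforms $\sigma$ into $\Phi_*\sigma=\big(D\Phi\,\sigma D\Phi^T/|\det D\Phi|\big)\circ\Phi^{-1}$.

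\begin{theorem}[Nonuniqueness in the interior]\label{TN}
Let $\Omega\subset\R^n$, $n\ge4$, be a bounded Lipschitz domain, and let $\overline\Gamma\ne\partial\Omega$. Given $n<p<\infty$ and $\delta>0$, there exist
\[
\sigma\in\bigcap_{q<\infty}W^{1,q}(\Omega,Sym_n),\quad\text{with}\quad\exp\Theta(|\nabla\sigma|)\in L^1(\Omega),\quad\|\sigma-I\|_{W^{1,p}(\Omega)}<\delta,
\]
and functions $a_\mu\in C^\infty(\overline\Omega)$, $0\le\mu\le1$, with $\|a_\mu-1\|_{C^1(\overline\Omega)}<\delta$, for which the following holds. The matrix $A(x,s)=\frac12(1+s)\sigma(x)$ belongs to $\mathcal H_q$, with $\lambda=2$, for all $n<q<\infty$, and
\[
\Lambda^\Gamma_{A(x,a_\mu)}=\Lambda^\Gamma_{\sigma}\qquad\text{for every }\mu\in[0,1].
\]
No two of the conductivities $A(x,a_\mu(x))$ are equal, or related by a bi-Lipschitz change of variables of $\Omega$.
\end{theorem}

The lack of uniqueness is due to the regularity and not to the structure of the class. The next statement is the only one which depends on the preprint \cite{O1}.

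\begin{theorem}[Uniqueness for smooth data]\label{TS}
Let $n\ge3$ and let $\partial\Omega$, $A\in\mathcal H_p$, $a$ and $b$ be $C^\infty$ up to the boundary. If $\Lambda^\Gamma_{\sigma_a}=\Lambda^\Gamma_{\sigma_b}$, then $a=b$ in $\Omega$.
\end{theorem}

In dimension three, Theorem \ref{T3} allows one to pass from $\Gamma$ to the interior with $p$ finite.

\begin{corollary}[Propagation to the interior for $n=3$]\label{Cor}
Let $n=3$, $p\ge30$, $A\in\mathcal H_p$ and $\Lambda^\Gamma_{\sigma_a}=\Lambda^\Gamma_{\sigma_b}$. Let $G\subset\Omega$ be a connected open set which contains $\Omega\cap B$ for some ball $B$ centred on $\Gamma$. If $a\ge b$ in $G$, then $a=b$ in $G$.
\end{corollary}

\begin{remark}
We have not optimized the exponent $30$, and we do not know whether Theorem \ref{T3} holds for all $p>3$. Theorem \ref{TN} does not cover full data, the Neumann-to-Dirichlet map, Lipschitz conductivities, or $n=3$.
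\end{remark}

\section{Solutions which double their frequency across a layer.}\label{S3}

Here points of $\R^4$ are written $(t,y,x_1,x_2)$, and $\mathbf e_1,\mathbf e_2$ are the unit vectors of the $x_1$ and $x_2$ axes. Let $k$ be a large real number, and choose
\[
\ep\in[k^{-1/5},2k^{-1/5}]\quad\text{such that $k\ep$ is an even integer.}
\]
Constants do not depend on $k$.

\begin{theorem}[One layer]\label{layer}
For all large $k$ there exist a smooth $\sigma:\R^4\to Sym_4$ and a smooth solution $u$ of \eqref{eq} such that

\textnormal{(a)} $\sigma=I$ for $t\le1$ and for $t\ge11$;

\textnormal{(b)} $u=e^{-kt}\cos ky$ for $t\le1$, and $u=e^{-k(2t-6)}\cos2ky$ for $t\ge11$;

\textnormal{(c)} $|\sigma-I|\le C\ep^2$ and $|\nabla\sigma|\le C$ everywhere, and $|\nabla\sigma|\le C\ep$ outside the slabs $\{\dist(y,2\pi\ep\mathbb Z)\le C\ep^2\}$;

\textnormal{(d)} $|D^s\sigma|+|D^su|\le C_sk^s$ for $t\ge0$ and $s=0,1,2,\dots$
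\end{theorem}

We shall first solve the equation up to exponentially small errors, and then move the errors into the coefficients by the following lemma. Its second part, which tolerates critical points, is a variant of a device of Miller and Mandache \cite{Mi,Ma}.

\begin{lemma}\label{absorb}
Let $u$ be a smooth function and $X$ a smooth vector field. In either of the following cases the symmetric matrix $B$, taken to be zero off $\supp X$, is smooth and satisfies $\dv(B\nabla u)=\dv X$.

\textnormal{(a)} $\nabla u\ne0$ on $\supp X$, and
\[
B=\frac{X\otimes\nabla u+\nabla u\otimes X}{|\nabla u|^2}-\frac{X\cdot\nabla u}{|\nabla u|^4}\,\nabla u\otimes\nabla u .
\]

\textnormal{(b)} $X$ is independent of $x_i$ and orthogonal to $\mathbf e_i$; near $\supp X$ we have $\partial_{x_i}u=-\kappa U\sin\kappa x_i$, with $U$ smooth and positive and $\kappa>0$ constant; and
\[
B=-\frac{2\sin\kappa x_i}{\kappa U}(X\otimes\mathbf e_i+\mathbf e_i\otimes X)
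-\Big(\frac{\cos\kappa x_i\,\dv X}{\kappa^2U}+\frac{2X\cdot\nabla u}{\kappa^2U^2}\Big)\mathbf e_i\otimes\mathbf e_i .
\]
\end{lemma}

\begin{proof}
In case (a), $B\nabla u=X$. In case (b),
\[
B\nabla u=2\sin^2(\kappa x_i)\,X+\frac{\sin2\kappa x_i}{2\kappa}\,(\dv X)\,\mathbf e_i ,
\]
and the divergence of this field is $(2\sin^2\kappa x_i+\cos2\kappa x_i)\dv X=\dv X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{layer}]
Everything will be $2\pi\ep$-periodic in $y$. We work in $|y|\le\pi\ep$ and set $Y=y/\ep^2$. For a positive function $w$, we write $f=\OO(w)$ on a set if $|D^sf|\le C_sk^{C_s}w$ there for all $s\ge0$. These bounds can be multiplied. If $f=\OO(w)$ and $|f|\ge w$, then $1/f=\OO(1/w)$.

\medskip\noindent\textit{Step 1. The solution between the slabs.}
Fix a smooth convex function $\phi(t)$ equal to $t$ for $t\le5$ and to $2t-6$ for $t\ge7$. Let $\eta=y-\pi\ep\operatorname{sgn}y$; as a periodic function, $\eta$ is smooth except at $y=0$. Define
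\[
P=\phi+\tfrac12(\pi^2\ep^2-\eta^2)\phi'',\qquad Q=\eta\phi',\qquad V+i\widetilde V=e^{-k(P+iQ)} .
\]
Since $k\ep$ is even, $V$ and $\widetilde V$ are smooth off the segment $[5,7]\times\{0\}$, and for $t\le5$ and $t\ge7$ the function $V$ is given by the formulas in (b). For $y\ne0$ the map $F=(P,Q)$ has differential
\[
DF=\begin{pmatrix}\phi'+r&-\eta\phi''\\ \eta\phi''&\phi'\end{pmatrix},\qquad r=\tfrac12|y|(2\pi\ep-|y|)\phi''' .
\]
Let $S_0=(\det DF)(DF^TDF)^{-1}$ and $\nabla^\perp=(\partial_y,-\partial_t)$. The Cauchy--Riemann equations for the exponential give
\begin{equation}\label{CR}
S_0\nabla V=\nabla^\perp\widetilde V,\qquad|\nabla V|\ge\tfrac12ke^{-kP}.
\end{equation}
When $r=0$ the matrix $DF$ is conformal. Hence $S_0-I$ equals $r$ times a smooth function of $(\phi',\eta\phi'',r)$. Note that $|r|\le C\ep|y|$ and $|\nabla r|\le C\ep$. Let $\chi_0(Y)$ be smooth, zero near $0$ and one for $|Y|\ge\frac12$, and set $S=I+\chi_0(Y)(S_0-I)$. This $2\times2$ matrix is smooth, it equals $I$ for $t\notin(5,7)$, and
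\begin{equation}\label{Sb}
|S-I|\le C\ep^2,\qquad|\nabla S|\le C\ep,\qquad|D^sS|\le C_s\ep^{-2s}.
\end{equation}
Fix $\chi(t,Y)$ which vanishes near $[5,7]\times[-\frac12,\frac12]$, with $1-\chi\in C_0^\infty((4,8)\times(-1,1))$. Then $\chi V$ and $\chi\widetilde V$ are smooth and $S=S_0$ on $\supp\chi$. By \eqref{CR},
\begin{equation}\label{Xstar}
\dv\big(S\nabla(\chi V)\big)=\dv X_*,\qquad X_*=VS\nabla\chi-\widetilde V\nabla^\perp\chi=\OO(e^{-kP}).
\end{equation}

\noindent\textit{Step 2. The solution inside the slabs.}
Fix a smooth $b(t)$, with $-2\le b\le1$, equal to $-2$ on $[4,8]$ and to $1$ outside $(3,9)$. Set
\[
\Psi=\phi(t)+\ep^3\big(Y^2+b(t)\big),\qquad L=2+\pi\max\phi'' .
\]
Since $0\le P-\phi\le\pi\ep^3|Y|\phi''$, we have
\begin{align}
\Psi&\le P-\ep^3&&\text{if }(t,Y)\in[4,8]\times[-1,1],\label{in}\\
\Psi&\ge P+\ep^3&&\text{if }(t,Y)\notin(3,9)\times(-L,L).\label{out}
\end{align}
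For $j\in\mathbb Z$ let $t_j=j\ep^2$, $T_j=(t-t_j)/\ep^2$, $k_j=k\phi'(t_j)$, and
\[
\Psi_j=\Psi+(t-t_j)^2,\qquad U_j=e^{-k\Psi_j}.
\]
Let $i(j)\in\{1,2\}$ have the parity of $j$. The function $U_j\cos k_jx_{i(j)}$ is an exact solution if the conductivity in the direction $\mathbf e_{i(j)}$ is
\[
\alpha_j=\frac{\dv(S\nabla U_j)}{k_j^2U_j}
=\frac{S\nabla\Psi_j\cdot\nabla\Psi_j-k^{-1}\dv(S\nabla\Psi_j)}{\phi'(t_j)^2}.
\]
We claim that
\begin{equation}\label{alpha}
|\alpha_j-1|\le C\ep^2,\qquad|\nabla\alpha_j|\le C\qquad\text{for }|T_j|\le1,\ |Y|\le L+2 .
\end{equation}
Indeed,
\[
|\nabla\Psi_j|^2=\big(\phi'(t)+\ep^3b'(t)+2(t-t_j)\big)^2+4\ep^2Y^2
\]
differs from $\phi'(t_j)^2$ by at most $C\ep^2$ and has bounded gradient. The other terms are controlled by \eqref{Sb}, together with $|D^2\Psi_j|\le C/\ep$, $|D^3\Psi_j|\le C$ and $k^{-1}\le\ep^5$.

Fix cutoff functions $\zeta(t,Y)$, $\theta$, $\tilde\theta$ with
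\begin{gather*}
\zeta\in C_0^\infty\big((1,11)\times(-L-2,L+2)\big),\qquad\zeta=1\text{ on }[2,10]\times[-L-1,L+1],\\
\theta\in C_0^\infty(-0.8,0.8),\quad\theta=1\text{ on }[-0.7,0.7],\qquad
\tilde\theta\in C_0^\infty(-1,1),\quad\tilde\theta=1\text{ on }[-0.8,0.8].
\end{gather*}
We define
\begin{gather*}
u=\chi V+\zeta\sum_j\theta(T_j)\,U_j\cos k_jx_{i(j)},\\
a_i=1+\zeta\sum_{j:\,i(j)=i}\tilde\theta(T_j)(\alpha_j-1),\qquad\sigma_0=S\oplus\operatorname{diag}(a_1,a_2).
\end{gather*}
The terms of the sum defining $a_i$ have disjoint supports, and the gradients of the cutoffs are at most $C\ep^{-2}$. By \eqref{Sb} and \eqref{alpha}, the pair $(\sigma_0,u)$ has the properties (a)--(d).

\medskip\noindent\textit{Step 3. Removal of the errors.}
By \eqref{Xstar},
\begin{equation}\label{err}
\dv(\sigma_0\nabla u)=\dv\Big(X_*+\sum_jX_j\Big),\qquad X_j=k_j^{-1}E_j\sin(k_jx_{i(j)})\,\mathbf e_{i(j)},
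\end{equation}
where
\[
E_j(t,y)=\dv\big(S\nabla(\zeta\theta(T_j)U_j)\big)-k_j^2a_{i(j)}\zeta\theta(T_j)U_j=\OO(U_j).
\]
The function $E_j$ vanishes for $|T_j|\ge0.8$. By the choice of $\alpha_j$, in the interior of $\{\zeta=1\}$ it also vanishes for $|T_j|\le0.7$. Fix $\zeta_0\in C_0^\infty((2,10)\times(-L-1,L+1))$, equal to one on $[3,9]\times[-L,L]$. We split the vector field in \eqref{err} into pieces $X$ of three kinds, and apply Lemma \ref{absorb} to each of them.

(1) Let $X=(1-\zeta_0)\sum_jX_j=\OO(e^{-k\Psi})$. On its support \eqref{out} holds and $u=V+\OO(e^{-k\Psi})$. Thus $u=\OO(e^{-kP})$ and, by \eqref{CR}, $|\nabla u|\ge e^{-kP}$. Part (a) of the lemma gives $B=\OO(e^{-k\ep^3})$.

(2) Let $X$ be the part of $\zeta_0X_j$ supported in $0.7\le\pm T_j\le0.8$, and let $l=j\pm1$. There $|T_l|\le0.3$, so that $U_j/U_l\le e^{-0.4k\ep^4}$. The only term of $u$ which depends on $x_{i(l)}$ is $U_l\cos k_lx_{i(l)}$, and the only one which depends on $x_{i(j)}$ is the term of index $j$. In particular $X\cdot\nabla u=\OO(U_j^2)$. Part (b), with $i=i(l)$, $\kappa=k_l$ and $U=U_l$, gives $B=\OO(e^{-0.4k\ep^4})$.

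(3) Let $X=\omega(T_l)X_*$, where $\omega\in C_0^\infty(-0.7,0.7)$ and $\sum_l\omega(T_l)=1$. On its support \eqref{in} holds and $\zeta=\theta(T_l)=1$. Hence
\[
X=\OO(e^{-k\Psi-k\ep^3}),\qquad u=\OO(e^{-k\Psi}),\qquad U_l\ge e^{-k\Psi-k\ep^4}.
\]
Part (b), again with $i=i(l)$, $\kappa=k_l$ and $U=U_l$, gives $B=\OO(e^{-k\ep^3+2k\ep^4})$.

The supports of these matrices have bounded overlap and lie in $\{1<t<11\}$. Since $k\ep^4\ge k^{1/5}$, their sum $\sum B$ is $\OO(e^{-0.4k^{1/5}})$. Therefore $\sigma=\sigma_0-\sum B$ still satisfies (a)--(d), and $\dv(\sigma\nabla u)=0$ by \eqref{err}.
\end{proof}

\section{Carleman weights in dimension three.}\label{S4}

In this section $n=3$, $B_r$ is the ball of radius $r$ centred at $0$, and constants are absolute. We take a small absolute constant $\delta>0$ and a large integer $J$, and we set
\[
R=2^J,\qquad\tau=R^{7/4}.
\]
We assume that the conductivity satisfies
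\begin{equation}\label{small}
\sigma=I\text{ outside }B_6,\qquad\|\nabla\sigma\|_{L^{30}(\R^3)}\le\delta J^{-29/30}.
\end{equation}

\begin{theorem}[Three spheres inequality at one frequency]\label{three}
Let $\delta$ be small enough, $J$ large enough, and assume \eqref{small}. If $u$ solves \eqref{eq} in $B_5$ and $|u|\le1$, then
\[
\sup_{B_{3/2}}|u|\le C\Big(e^{2\tau}\sup_{B_1}|u|+e^{-\tau/10}\Big).
\]
\end{theorem}

The weight will be given extra convexity where $\nabla\sigma$ is large. For lower order terms, the adaptation of Carleman weights to the places where the coefficients concentrate goes back to \cite{W,KT}. Our first lemma supplies convexity in one direction, which we cannot prescribe. The second will take care of the plane orthogonal to that direction.

\begin{lemma}\label{convex}
Given $z_1,\dots,z_N\in\R^3$ and $\rho>0$, there exist unit vectors $n_i$ and a smooth convex function $H$ on $\R^3$ such that $D^2H\ge n_i\otimes n_i$ in $B(z_i,\rho)$ and
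\[
|\nabla H|\le CN^{1/3}\rho,\qquad|D^2H|\le C,\qquad|D^3H|\le C/\rho .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\rho=1$. Let $\mathcal B$ be the closed ball of volume $N$ centred at $0$. Consider the $N$-tuples of measurable functions $\theta_i\ge0$ on $\mathcal B$ with $\sum_i\theta_i=1$ and $\int\theta_i=1$, and put $b_i=\int q\,\theta_i(q)\,dq$. These $N$-tuples form a convex, weak-$*$ compact set. Choose one which minimizes $\sum|z_i-b_i|^2$, and let $y_i=z_i-b_i$.

By the first order condition, the same $N$-tuple maximizes $\sum\int y_i\cdot q\,\theta_i(q)\,dq$, the $y_i$ being held fixed. This is an optimal transport problem between $\mathcal B$ and $\{1,\dots,N\}$. By Kantorovich duality \cite{V} there are numbers $h_i$ such that $\theta_i$ vanishes almost everywhere outside
\[
\mathcal C_i=\{q\in\mathcal B:\ y_i\cdot q-h_i=K(q)\},\qquad K(q)=\max_l\,(y_l\cdot q-h_l).
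\]
The set $\mathcal C_i$ is convex, contains $b_i$ and has volume at least one. Hence it contains a segment $[b_i,b_i+e/2]$ with $|e|=1$. Let
\[
H_0(z)=\max_{q\in\mathcal B}\Big(z\cdot q-\tfrac12|q|^2-K(q)\Big).
\]
This function is convex. Its gradient is the maximizing $q$, so it is $1$-Lipschitz and takes values in $\mathcal B$. Moreover $\nabla H_0(y_i+q)=q$ for $q\in\mathcal C_i$, and in particular $\nabla H_0(z_i+se)=b_i+se$ for $0\le s\le\frac12$.

Let $\widetilde H$ be $H_0$ minus its tangent affine function at $z_i$. By convexity $\widetilde H\ge0$ and $\widetilde H(z)\ge\frac12e\cdot(z-z_i)-\frac18$. Consequently
\[
\int_{B(z_i,1)}\Delta H_0=\int_{\partial B(z_i,1)}\partial_r\widetilde H\ge\int_{\partial B(z_i,1)}\widetilde H\ge c>0 .
\]
Thus $\int_{B(z_i,1)}D^2H_0\ge\frac c3\,n_i\otimes n_i$ for some unit vector $n_i$. We take $H=\varphi*H_0$, with a fixed nonnegative $\varphi\in C_0^\infty$ such that $\varphi\ge3/c$ on $B_2$.
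\end{proof}

For a unit vector $\nu$ and a symmetric matrix $g$ close to $I$, we set
\[
\Pi(\nu,g)=g^{-1}-\frac{g^{-1}\nu\otimes g^{-1}\nu}{g^{-1}\nu\cdot\nu}=e\otimes e+e'\otimes e' ,
\]
where $e,e'$ is any $g$-orthonormal basis of the plane $\nu^\perp$. This matrix is smooth in $(\nu,g)$ and even in $\nu$, and its kernel is $\R\nu$. We sum over repeated indices and write $\Pi:M=\Pi^{ab}M_{ab}$.

\begin{lemma}\label{planar}
Let $\Pi=\Pi(\nu,g)$ be constant, let $f\in C_0^3(\R^3,\nu^\perp)$ and let $\rho>0$. There is a function $\xi$, supported within distance $2\rho$ of $\supp f$, such that
\[
|\Pi:D^2\xi-\dv f|\le C\rho^{-1}\|f\|_\infty,\qquad\|D^s\xi\|_\infty\le C\rho\|D^sf\|_\infty,\quad0\le s\le3 .
\]
\end{lemma}

\begin{proof}
Give $\nu^\perp$ the Euclidean structure induced by $g$, so that $\Pi:D^2$ is its Laplacian. Let $E$ be the planar fundamental solution multiplied by a cutoff which is supported in the unit disc and equals one near $0$. Put $E_\rho=E(\cdot/\rho)$. Then $\|\nabla E_\rho\|_{L^1}=C\rho$, and $\Delta E_\rho$ is the Dirac mass plus $\rho^{-2}\varphi(\cdot/\rho)$ for a fixed $\varphi\in C_0^\infty$. Take $\xi=E_\rho*\dv f$, the convolution being along the planes parallel to $\nu^\perp$. The divergence involves only tangential derivatives, so it can be moved onto the kernels. This gives both estimates.
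\end{proof}

We now expand $\sigma^{-1}-I$ in a basis of compactly supported wavelets of class $C^3$. We use the embedding $W^{1,30}\subset B^1_{30,30}$ and the wavelet description of Besov spaces \cite[Chapter 6]{Me}. They give a decomposition into symmetric matrices
\[
\sigma^{-1}=g_0+\sum_{j\ge0}\sum_{l\in\mathbb Z^3}\gamma_{jl},\qquad\supp\gamma_{jl}\subset B(2^{-j}l,C2^{-j}),
\]
where $g_0-I$ is supported in a fixed ball, $|D^s\gamma_{jl}|\le c_{jl}2^{j(s-1)}$ for $0\le s\le3$, and
\[
\|g_0-I\|_{C^3}+\Big(\sum_j\delta_j^{30}\Big)^{1/30}\le C\delta J^{-29/30},\qquad\delta_j^{30}:=2^{-3j}\sum_lc_{jl}^{30}.
\]
In particular $c_{jl}\le2^{j/10}\delta_j$ and, by H\"older's inequality,
\begin{equation}\label{sumd}
\sum_{j<J}\delta_j\le C\delta .
\end{equation}
From now on $g$ is the Riemannian metric $g_0+\sum_{j<J}\sum_l\gamma_{jl}$. It satisfies
\begin{equation}\label{gb}
\begin{gathered}
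\|g-I\|_{C^{0,9/10}}+\|Dg\|_{L^{30}}\le C\delta,\qquad|g-\sigma^{-1}|\le CR^{-9/10},\\
|D^sg|\le CR^{s-9/10}\quad(s=1,2).
\end{gathered}
\end{equation}

\begin{theorem}[The weight]\label{weight}
If $\delta$ is small enough, there is a $C^3$ function $\psi$ on $\mathcal A=\{\frac12\le|x|\le4\}$ such that
\begin{equation}\label{psib}
\big\|\psi-|x|^{-1}\big\|_{C^1(\mathcal A)}\le C\delta,\qquad|D^2\psi|\le CR^{7/10},\qquad|D^3\psi|\le CR^{3/2},
\end{equation}
and such that, for every $g$-orthonormal pair $N,e$ with $N$ parallel to $\nabla_g\psi$,
\begin{equation}\label{pc}
\Hess_g\psi(N,N)+\Hess_g\psi(e,e)\ge\tfrac1{100}.
\end{equation}
\end{theorem}

\begin{proof}
For a unit vector $\nu$ let $\Pi=\Pi(\nu,g(x))$ and
\[
L_\nu=\Pi:D^2-\beta(\Pi,Dg)\cdot\nabla,\qquad
\beta^c(\Pi,Dg)=\Pi^{ab}\Pi^{cd}\big(\partial_ag_{bd}-\tfrac12\partial_dg_{ab}\big).
\]
This is the Laplace--Beltrami operator of the planes parallel to $\nu^\perp$. If $\nu^\perp$ is spanned by $N$ and $e$, then $\nabla_g\psi=\Pi\nabla\psi$, and the left side of \eqref{pc} equals $L_\nu\psi$. We shall use that $\beta$ is linear in $Dg$ and that, for constant $\Pi$,
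\begin{equation}\label{tang}
\beta^c(\Pi,D\gamma)=\partial_a\big(\Pi^{ab}\Pi^{cd}\gamma_{bd}-\tfrac12\Pi^{ac}\Pi^{bd}\gamma_{bd}\big)
\end{equation}
is the divergence of a field with values in $\nu^\perp$.

\medskip\noindent\textit{Step 1. The large terms.}
Let $j<J$. The terms $\gamma_{jl}$ with $c_{jl}\le\delta_j$ need no treatment: by \eqref{sumd}, all of them together with $g_0$ contribute at most $C\delta$ to $|Dg|$. For $M=1,2,4,\dots$ consider the indices $l$ with $M\delta_j<c_{jl}\le2M\delta_j$. There are at most $2^{3j}M^{-30}$ of them, so only $M\le2^{j/10}$ occurs. Put
\[
\rho=2^{-j}M^2\le M^{-8}.
\]
Divide $\R^3$ into cubes of side $\rho$, and group these indices according to the cube which contains $2^{-j}l$. For each nonempty group $Q$, which we say is of type $(j,M)$, let $x_Q$ be the centre of the cube and $\gamma_Q=\sum_{l\in Q}\gamma_{jl}$. Then
\[
|D^s\gamma_Q|\le C\delta_jM2^{j(s-1)},\qquad0\le s\le3 .
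\]
The $2\rho$-neighbourhood of $\supp\gamma_Q$ lies in a ball $B_Q=B(x_Q,C_1\rho)$, with $C_1\ge1$ absolute. The balls of one type have bounded overlap.

\medskip\noindent\textit{Step 2. A change of variables.}
We define maps $\Phi_j$ inductively, starting from $\Phi_0(x)=x$. Suppose that $\Phi_j$ is given and $|D\Phi_j-I|\le\frac12$. For each $M$ we apply Lemma \ref{convex}, with radius $3C_1\rho$, to the points $\Phi_j(x_Q)$ with $Q$ of type $(j,M)$. We obtain unit vectors $n_Q$ and a convex function $H_{jM}$ with
\begin{equation}\label{Hb}
|\nabla H_{jM}|\le C2^jM^{-10}\rho=CM^{-8},\qquad|D^2H_{jM}|\le C,\qquad|D^3H_{jM}|\le C2^jM^{-2}.
\end{equation}
Let $\nu_Q$ be the unit vector in the direction of $D\Phi_j(x_Q)^Tn_Q$, and let $\Pi_Q=\Pi(\nu_Q,g(x_Q))$. By \eqref{tang} and Lemma \ref{planar}, applied to each component, there is a vector field $\xi_Q$ supported in $B_Q$ such that
\begin{equation}\label{xi}
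\big|\Pi_Q:D^2\xi_Q-D\Phi_j(x_Q)\,\beta(\Pi_Q,D\gamma_Q)\big|\le\frac{C\delta_j}{M},\qquad|D^s\xi_Q|\le C\delta_jM^32^{j(s-2)} .
\end{equation}
Set $\Phi_{j+1}=\Phi_j+\sum\xi_Q$, the sum being over all $M$ and all $Q$ of type $(j,M)$. Since $M\le2^{j/10}$,
\begin{equation}\label{Phib}
|D^s(\Phi_{j+1}-\Phi_j)|\le C\delta_j2^{j(s-17/10)},\qquad0\le s\le3 .
\end{equation}
By \eqref{sumd}, $\|\Phi_{j+1}-\mathrm{id}\|_{C^{1,7/10}}\le C\delta$, so the induction continues if $\delta$ is small.

Let $\Phi=\Phi_J$. If $Q$ is of type $(j,M)$ and $x\in B_Q$, then \eqref{gb}, \eqref{Phib} and $2^{-j}\le\rho$ give
\begin{equation}\label{freeze}
\begin{gathered}
|\Phi(x)-\Phi_j(x_Q)|<3C_1\rho,\\
|D\Phi(x)-D\Phi_j(x_Q)|+|g(x)-g(x_Q)|\le C\rho^{7/10}\le CM^{-4}.
\end{gathered}
\end{equation}

\noindent\textit{Step 3. Every plane is controlled.}
Fix $x$ and $\nu$, and let $\Pi=\Pi(\nu,g(x))$. For a function $F$ we write
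\[
[F]=\Pi:\big(D\Phi^T\,D^2F(\Phi)\,D\Phi\big),
\]
so that $[F]\ge0$ if $F$ is convex, and
\begin{equation}\label{chain}
L_\nu(F\circ\Phi)=[F]+\nabla F(\Phi)\cdot L_\nu\Phi .
\end{equation}
Suppose that $x\in B_Q$. Let $m=D\Phi(x)^Tn_Q$ and $\omega=(\Pi m\cdot m)^{1/2}$. The first line of \eqref{freeze} gives $[H_{jM}]\ge\omega^2$. On the other hand, $\omega$ is comparable to the distance of $m$ from the line $\R\nu$. So the second line of \eqref{freeze} gives $\min_\pm|\nu\pm\nu_Q|\le C(\omega+M^{-4})$, and then
\[
|\Pi-\Pi_Q|\le C(\omega+M^{-4}).
\]
This is where $n=3$ is essential: a single normal vector determines the plane. Together with \eqref{xi} and \eqref{freeze}, we obtain
\[
\big|\Pi:D^2\xi_Q-D\Phi\,\beta(\Pi,D\gamma_Q)\big|\le C\delta_j\big(M^{-1}+M^3\omega\big)\le C\delta_jM^{-1}+\delta_jM^7[H_{jM}] .
\]
Outside $B_Q$ the left side vanishes. We sum over all $Q$, using the bounded overlap, and add the terms left untreated in Step 1. If $C_2$ is a large enough absolute constant, the convex function
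\[
H=C_2\sum_{j<J}\sum_M\delta_jM^7H_{jM}
\]
satisfies, for all $x$ and $\nu$,
\begin{equation}\label{key}
5\,|L_\nu\Phi|\le C\delta+[H].
\end{equation}
By \eqref{Hb} and \eqref{sumd}, $|\nabla H|\le C\delta$, $|D^2H|\le CR^{7/10}$ and $|D^3H|\le CR^{3/2}$. We normalize $H(0)=0$.

Finally let $F_0(z)=|z|^{-1}$ and $\psi=(F_0+H)\circ\Phi$. The bounds on $H$ and \eqref{Phib} give \eqref{psib}. Since $|\nabla(F_0+H)|\le5$ on $\Phi(\mathcal A)$, \eqref{chain} and \eqref{key} give $L_\nu\psi\ge[F_0]-C\delta$. If $\nu^\perp$ contains $\nabla_g\psi$, then $|\nu\cdot x|\le C\delta$, and hence
\[
[F_0]\ge(I-\nu\otimes\nu):D^2F_0(x)-C\delta\ge|x|^{-3}-C\delta\ge\tfrac1{64}-C\delta .
\]
This proves \eqref{pc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Until \eqref{carl0}, the operators $\nabla$, $\Delta$, $\Hess$, the scalar products and the $L^2$ norms refer to $g$. Let $N=\nabla\psi/|\nabla\psi|$ and
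\[
m=\Hess\psi(N,N)-\tfrac1{200},\qquad f=\Delta\psi+2m .
\]
By \eqref{gb} and \eqref{psib}, $|\nabla\psi|$ is comparable to one and
\begin{equation}\label{otau}
|\Hess\psi|^2+m^2+f^2+|\nabla f|\le CR^{3/2}=C\tau^{6/7}.
\end{equation}
For smooth $v$ supported in the interior of $\mathcal A$ we write
\[
Pv:=e^{\tau\psi}\Delta(e^{-\tau\psi}v)=P_1v+P_2v+2\tau mv,
\]
where $P_1v=\Delta v+\tau^2|\nabla\psi|^2v$ and $P_2v=-2\tau\langle\nabla\psi,\nabla v\rangle-\tau fv$. Integration by parts gives
\[
\int P_1v\,P_2v=2\tau\int\big(\Hess\psi(\nabla v,\nabla v)+m|\nabla v|^2\big)+\frac{\tau^3}{100}\int|\nabla\psi|^2v^2+\tau\int v\langle\nabla f,\nabla v\rangle .
\]
By \eqref{pc}, the form $\Hess\psi+mg$ is at least $\frac1{200}$ on unit vectors orthogonal to $N$. The first integrand on the right is therefore at least $\frac1{400}|\nabla v|^2-C\tau^{6/7}\langle N,\nabla v\rangle^2$. Furthermore
\[
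\|\langle N,\nabla v\rangle\|^2\le C\tau^{-2}\|P_2v\|^2+C\tau^{6/7}\|v\|^2 .
\]
We expand $\|P_1v+P_2v\|^2$. By \eqref{otau}, the negative terms, the term containing $\nabla f$, and $\|2\tau mv\|^2$ are all bounded by $C\tau^{-1/7}\big(\|P_2v\|^2+\tau\|\nabla v\|^2+\tau^3\|v\|^2\big)$. So, for large $J$,
\begin{equation}\label{carl0}
\|P_1v\|^2+\tau\|\nabla v\|^2+\tau^3\|v\|^2\le C\|Pv\|^2 .
\end{equation}
Since $g$ is uniformly close to $I$, we have $\|D^2v\|\le C\|\Delta_gv\|+CR^{1/10}\|Dv\|$. Thus
\[
\|v\|_*:=\|D^2v\|+\tau\|Dv\|+\tau^2\|v\|\le C\tau^{1/2}\|Pv\| .
\]

Let $\mathcal L=\dv(\sigma\nabla\,\cdot\,)$. By \eqref{gb}, $\mathcal L-\Delta_g=r^{ab}\partial_{ab}+W^a\partial_a$ with $|r|\le CR^{-9/10}$ and $\|W\|_{L^{30}}\le C$. H\"older's inequality and the interpolation inequality $\|h\|_{L^{15/7}}\le C\|h\|^{9/10}\|Dh\|^{1/10}$ yield
\[
\|e^{\tau\psi}(\mathcal L-\Delta_g)(e^{-\tau\psi}v)\|\le C\big(R^{-9/10}+\tau^{-9/10}\big)\|v\|_* .
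\]
As $\tau^{1/2}=R^{7/8}$ and $\frac78<\frac9{10}$, this term can be absorbed for large $J$. We conclude that
\begin{equation}\label{carl}
\tau^{3/2}\|e^{\tau\psi}w\|\le C\|e^{\tau\psi}\mathcal Lw\|
\end{equation}
for all $w\in H^2$ supported in the interior of $\mathcal A$.

The conductivity is H\"older continuous, so $u$ satisfies the interior gradient estimates, and then $u\in H^2_{loc}$ by difference quotients. We apply \eqref{carl} to $w=\chi u$, where $\chi$ is a cutoff equal to one on $\{\frac34\le|x|\le3\}$. For small $\delta$ we have $\psi\le2.01$ on $\mathcal A$, $\psi\ge0.49$ for $|x|\le2$, and $\psi\le0.35$ for $|x|\ge3$. Hence
\[
\|u\|_{L^2(B_2)}\le C\Big(e^{2\tau}\sup_{B_1}|u|+e^{-\tau/10}\Big),
\]
and the local boundedness estimate finishes the proof.
\end{proof}

\section{Proofs of the main theorems.}\label{S5}

\subsection{Unique continuation.}

\begin{proof}[Proof of Theorem \ref{T4}]
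It is enough to treat $n=4$, since one can add variables on which nothing depends, with conductivity one in those directions.

We first choose the widths of the layers. Let
\[
\Theta_1(s)=\sqrt s+\sum_{K=1}^\infty K\,\Theta(Ks)\,\mathbf 1_{\{s\ge m_K\}},
\]
where $m_K\to\infty$ so fast that $\Theta_1$ still satisfies \eqref{Theta}. For large $j$ let $G_j$ be the largest power of two with $\Theta_1(G_j)\le j$. The value $2^m$ is taken for at most $\Theta_1(2^{m+1})$ indices $j$. Therefore
\[
G_j\le j^2,\qquad\sum_jG_j^{-1}<\infty,\qquad\Theta(KG_j)=o(j)\quad\text{for every }K .
\]

Let $(\sigma_j,u_j)$ be the pair given by Theorem \ref{layer} for $k=2^j/G_j$. The corresponding $\ep$ is at most $2^{-j/6}$ if $j$ is large. Fix a large $j_0$, and for $j\ge j_0$ put
\[
s_j=-12\sum_{i\ge j}G_i^{-1},\qquad c_{j_0}=1,\qquad c_{j+1}=c_j\exp(-18\cdot2^j/G_j).
\]
In the layer $s_j\le t\le s_{j+1}$ we define
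\[
(\sigma,u)=(\sigma_j,c_ju_j)\big(G_j(t-s_j),G_jy,G_jx_1,G_jx_2\big).
\]
For $t\le s_{j_0}$ we use the formula with $j=j_0$, and for $t\ge0$ we set $(\sigma,u)=(I,0)$.

On both sides of $t=s_j$ we have $\sigma=I$ and $u=c_je^{-2^j(t-s_j)}\cos2^jy$. So $\sigma$ and $u$ are smooth and satisfy \eqref{eq} for $t<0$, and (b) and (c) hold. In the $j$-th layer
\begin{equation}\label{flat}
|\sigma-I|\le C2^{-j/3},\qquad|D^s\sigma|\le C_s2^{js},\qquad|D^su|\le C_sc_j2^{js},
\end{equation}
and $c_j2^{js}\to0$ for every $s$. Thus $\sigma$ is continuous, $u$ and $\sigma\nabla u$ are smooth in $\R^4$, and \eqref{eq} holds everywhere.

Let $B$ be a ball. In the part of $B$ lying in the $j$-th layer we have $|\nabla\sigma|\le CG_j2^{-j/6}$, except on a set of measure at most $C_B2^{-j/6}$, where $|\nabla\sigma|\le CG_j$. Hence
\[
\int_B|\nabla\sigma|^p\le C_{B,p}\sum_{j\ge j_0}j^{2p}2^{-j/6},\qquad
\int_Be^{\Theta(K|\nabla\sigma|)}\le C_{B,K}\Big(1+\sum_je^{o(j)}2^{-j/6}\Big)<\infty .
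\]
Since $\sigma$ is continuous across $t=0$, this proves (a). The last assertion follows by letting $j_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We iterate Theorem \ref{three} on balls of radius about $1/J$. As in the log-Lipschitz case \cite{J}, what matters is that $\sum1/J$ diverges.

After a linear change of variables and a normalization of $u$, any given point is the centre of a ball $B$ such that $|\sigma-I|\le10^{-2}$ and $|u|\le1$ on $2B\Subset\Omega$. By connectedness it suffices to show that if $u$ vanishes on a ball $D\subset B$, then it vanishes on $B$.

For small $\rho>0$ let $Z_\rho$ be the set of the $x\in B$ such that
\[
\int_{B(x,s)}|\nabla\sigma|^{30}>s^2\qquad\text{for some }s<\rho .
\]
By Vitali's lemma there are disjoint balls $B(x_i,s_i)$ with this property such that the balls $B(x_i,5s_i)$ cover $Z_\rho$. The union $E$ of the disjoint balls satisfies
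\[
\sum s_i^2\le\int_E|\nabla\sigma|^{30},\qquad|E|\le C\rho\sum s_i^2 .
\]
As $\rho\to0$ it follows first that $|E|\to0$, and then that $\sum s_i^2\to0$. So the orthogonal projection of $Z_\rho$ on any plane has outer area tending to zero. Consequently the following points are dense in $B$: those which can be joined to a point of $D$ by a segment which avoids some $Z_\rho$. We fix such a segment $\ell$ and show that $u=0$ on it.

Let $x\in\ell$, $T=\sigma(x)^{1/2}$, $r_J=c/J$ and $\tau_J=2^{7J/4}$. If $7r_J<\rho$, the conductivity $\tilde\sigma(z)=T^{-1}\sigma(x+r_JTz)T^{-1}$ satisfies $\tilde\sigma(0)=I$ and
\[
\int_{B_6}|\nabla\tilde\sigma|^{30}\le Cr_J^{27}\int_{B(x,7r_J)}|\nabla\sigma|^{30}\le Cr_J^{29}.
\]
We cut off $\tilde\sigma-I$ between $B_5$ and $B_6$. By Morrey's inequality the result satisfies \eqref{small}, provided that $c$ is a small absolute constant. Theorem \ref{three} gives, for all $x\in\ell$ and all large $J$,
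\begin{equation}\label{step}
\sup_{B(x,1.4r_J)}|u|\le C\Big(e^{2\tau_J}\sup_{B(x,1.1r_J)}|u|+e^{-\tau_J/10}\Big).
\end{equation}

Let $\mathcal P(x,J)$ be the statement that $|u|\le e^{-3\tau_J}$ on $B(x,1.1r_J)$. Since $\tau_J=128\,\tau_{J-4}$, \eqref{step} shows that for large $J$
\[
\mathcal P(x,J)\ \Longrightarrow\ \mathcal P(x',J-4)\qquad\text{if }x,x'\in\ell,\ |x-x'|\le r_J/5 .
\]
At the endpoint of $\ell$ which lies in $D$, $\mathcal P$ holds for all large $J$. Because $\sum_ir_{J+4i}=\infty$, we can start there with index $J+4i$, $i$ large, and arrive at any point of $\ell$ with index $J$. Thus $|u|\le e^{-3\tau_J}$ on $\ell$ for all large $J$, and $u=0$ on $\ell$.
\end{proof}

\subsection{The local D-N map.}

\begin{proof}[Proof of Theorem \ref{TN}]
We first transplant the solution of Theorem \ref{T4} to $\Omega$. Choose a ball $D$ centred on $\partial\Omega$, with $\overline D\cap\overline\Gamma=\emptyset$, whose boundary contains a point $x^*\notin\overline\Omega$. Let $\kappa$ be the inversion in the unit sphere centred at $x^*$, followed by a rigid motion such that $\kappa(D)=\{t<0\}$. The bounded domain $\Omega'=\kappa(\Omega)$ meets $\{t<0\}$, and $\kappa(\overline\Gamma)\subset\{t>0\}$. Moreover $\kappa_*I=h_0^2I$, where $h_0(x)=|x-\kappa(\infty)|^{2-n}$. Fix a smooth bounded domain $\Omega''\Supset\Omega'$ whose closure does not contain $\kappa(\infty)$.

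Let $(\sigma^0,u)$ be the pair constructed in the proof of Theorem \ref{T4}. If $j_0$ is large, then $u\not\equiv0$ in $\Omega'$. Let $h>0$ solve $\dv(\sigma^0\nabla h)=0$ in $\Omega''$, with $h=h_0$ on $\partial\Omega''$. As $j_0\to\infty$, the operator $\dv(\sigma^0\nabla\,\cdot\,)$ tends to $\Delta$ in the operator norm from $W^{2,p}(\Omega'')$ to $L^p(\Omega'')$. Since $h_0$ is harmonic, $h\to h_0$ in $W^{2,p}(\Omega'')$, and hence in $C^1$. We define on $\Omega$
\[
\sigma=(\kappa^{-1})_*(h^2\sigma^0),\qquad w=(u/h)\circ\kappa .
\]
Then $\sigma\to I$ in $W^{1,p}(\Omega)$ and $|\nabla\sigma|\le C(1+|\nabla\sigma^0|\circ\kappa)$. So $\sigma$ and $A$ have the stated properties if $j_0$ is large.

Since $h^2\sigma^0\nabla(u/h)=h\sigma^0\nabla u-u\sigma^0\nabla h$ is divergence free, $w$ solves \eqref{eq}. It vanishes near $\overline\Gamma$, but not identically. By \eqref{flat} and Schauder estimates on balls of radius $2^{-j}$, we have $|D^sh|\le C_s2^{js}$ in the $j$-th layer, near $\overline{\Omega'}$. Therefore $w\in C^\infty(\overline\Omega)$. We multiply $w$ by a small constant and set
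\[
c=1+\mu w,\qquad a_\mu=2c^2-1,\qquad\text{so that}\quad A(x,a_\mu(x))=c^2\sigma .
\]

The rest is the conformal argument of \cite{DKN}. For $v\in H^1(\Omega)$ with trace $f\in H^{1/2}_{co}(\Gamma)$,
\[
c^2\sigma\nabla v\cdot\nabla v=\sigma\nabla(cv)\cdot\nabla(cv)-\sigma\nabla c\cdot\nabla(cv^2).
\]
The last term has integral zero by Green's formula, because $c$ solves \eqref{eq}, $\nabla c=0$ on $\Gamma$, and $v=0$ on $\partial\Omega\setminus\Gamma$. As $c=1$ on $\Gamma$, the map $v\mapsto cv$ is a bijection of the set of functions with trace $f$. Minimizing over this set, we get $\Lambda^\Gamma_{c^2\sigma}=\Lambda^\Gamma_\sigma$.

Finally, the quantity
\[
\mathcal V(\mu)=\int_\Omega\det(c^2\sigma)^{\frac1{n-2}}=\int_\Omega(1+\mu w)^{\frac{2n}{n-2}}(\det\sigma)^{\frac1{n-2}}
\]
is invariant under bi-Lipschitz changes of variables, and it is strictly convex in $\mu$. Changing the sign of $w$ if necessary, we have $\mathcal V'(0)\ge0$. Then $\mathcal V$ is strictly increasing on $[0,1]$.
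\end{proof}

\begin{remark}
If $\Omega\subset\{t<0\}$ is a cube and $\Gamma\subset\{t=0\}$ is one of its faces, the conformal argument applies directly to $\sigma=\sigma^0$ and $w=u$. Then $a_1-a_0$ vanishes to infinite order on $\Gamma$, as \cite{AG2} requires, but it does not vanish identically near any point of $\Gamma$. So for $n\ge4$ the boundary determination of \cite{AG2} does not extend even to a neighbourhood of $\Gamma$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{TS}]
We may assume that $\Gamma\neq\partial\Omega$. By \cite[Theorem 1.1]{O1}, two smooth metrics on a compact connected manifold of dimension $n\ge3$ with the same local D-N map differ by a diffeomorphism which is smooth up to the boundary and fixes $\Gamma$ pointwise. We apply this to the metrics $(\det\sigma)^{1/(n-2)}\sigma^{-1}$ associated with $\sigma_a$ and $\sigma_b$. We get such a diffeomorphism $\Phi$ with $\Phi_*\sigma_a=\sigma_b$, and we must show that $X=\Phi-\mathrm{id}$ vanishes. For conformal families this step is due to Lionheart \cite{L}.

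Write $\sigma=\sigma_a$ and $\sigma_b-\sigma_a=(b-a)M$, where $M=\int_0^1D_sA(x,a+r(b-a))\,dr$ is smooth and positive definite. Then
\begin{equation}\label{rig}
\frac{D\Phi\,\sigma D\Phi^T}{\det D\Phi}-\sigma=(b-a)M+(\sigma_b\circ\Phi-\sigma_b).
\end{equation}
Let $x^0\in\overline\Omega$ be a point where $X$ and $DX$ vanish. We project \eqref{rig} orthogonally to $M(x)$ in $Sym_n$ and use the mean value formula. Near $x^0$ this gives a homogeneous linear first order system for $X$, with smooth coefficients. Its principal part at $x^0$ is the condition
\begin{equation}\label{lin}
DX\,\sigma+\sigma DX^T-(\dv X)\,\sigma\in\R M .
\end{equation}

We claim that \eqref{lin}, with coefficients frozen at $x^0$, has no nonzero solution which is a homogeneous cubic polynomial. After a linear change of variables, $\sigma=I$ and $M$ is diagonal. Taking the trace, we can write \eqref{lin} as
\[
DX+DX^T=fN,\qquad N=\frac{\operatorname{tr}M}{n-2}\,I-M,
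\]
with $f$ a quadratic form. As $M>0$, at least three diagonal entries of $N$ are positive, say $N_1,N_2,N_3$. The Saint-Venant compatibility conditions give $N_j\partial_{ik}f=0$ for distinct $i,j,k$, and $N_j\partial_{ii}f+N_i\partial_{jj}f=0$ for $i\ne j$. These imply $f=0$. So $X$ is an infinitesimal rigid motion, and the claim follows.

By the claim, the twice differentiated system can be solved for $D^3X$ near $x^0$. It expresses $D^3X$ linearly in $X$, $DX$, $D^2X$, with smooth coefficients. By uniqueness for ordinary differential equations, the closed set where $X$, $DX$ and $D^2X$ all vanish is also open in $\overline\Omega$. It remains to see that this set contains $\Gamma$.

On $\Gamma$ we have $X=0$ and $DX=v\otimes\nu$, where $\nu$ is the normal and $d=\det D\Phi=1+v\cdot\nu>0$. The left side $E$ of \eqref{rig} is a multiple of $M$ there, so it is definite or zero. But
\[
E\nu\cdot\nu=(d-1)\,\sigma\nu\cdot\nu,\qquad E\xi\cdot\xi=(d^{-1}-1)\,\sigma\xi\cdot\xi\quad\text{for }\xi\perp v .
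\]
Hence $d=1$ and $E=0$. Then $E\nu=(\sigma\nu\cdot\nu)v$ gives $v=0$. Thus $DX=0$ on $\Gamma$, and so $D^2X=v'\otimes\nu\otimes\nu$ there. Differentiating the system in the normal direction, we find
\[
v'\otimes\sigma\nu+\sigma\nu\otimes v'-(v'\cdot\nu)\sigma\in\R M .
\]
The same two tests give $v'=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Given Theorem \ref{T3}, this is the argument of localized potentials \cite{G}. We shrink $B$ so that $B\cap\partial\Omega\subset\Gamma$ and $\sigma_a$ has a positive definite $W^{1,p}$ extension to $\Omega\cup B$. Suppose that $a>b$ on a closed ball $D\subset G$. Let $\mathcal S$ be the space of the solutions for $\sigma_a$ with trace in $H^{1/2}_{co}(\Gamma)$. By the Dirichlet principle, $\int_\Omega(\sigma_a-\sigma_b)\nabla u\cdot\nabla u\le0$ for $u\in\mathcal S$. Hence
\[
\|\nabla u\|_{L^2(D)}\le C\|\nabla u\|_{L^2(\Omega\setminus G)},\qquad u\in\mathcal S .
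\]
Fix a nonconstant $u_0\in\mathcal S$. By this inequality and the Riesz theorem, there is a field $F\in L^2(\Omega)$, equal to $\nabla u_0$ in $D$ and to zero in $G\setminus D$, which is orthogonal to $\nabla u$ for all $u\in\mathcal S$. Let $v\in H^1_0(\Omega)$ satisfy
\[
\int_\Omega\sigma_a\nabla v\cdot\nabla\varphi=\int_\Omega F\cdot\nabla\varphi,\qquad\varphi\in H^1_0(\Omega).
\]
Both sides vanish for $\varphi\in\mathcal S$, so the identity holds for every $\varphi\in H^1(\Omega)$ with trace in $H^{1/2}_{co}(\Gamma)$. Thus $v$, extended by zero, is a solution in the connected set $(G\cup B)\setminus D$. By Theorem \ref{T3}, $v=0$ there.

We take for $\varphi$ the product of $u_0$ and a function in $C_0^\infty(G)$ equal to one near $D$. This gives $\int_D|\nabla u_0|^2=\int_D\sigma_a\nabla v\cdot\nabla u_0=0$. By Theorem \ref{T3} again, $u_0$ is constant, a contradiction.
\end{proof}

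\end{document}
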